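\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\Ev}{E_{\mathrm{vol}}}

\begin{document}

\title{Sharp interface limit of the Navier-Stokes-Korteweg system in two and three dimensions with density-dependent viscosity and capillarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The main result of this paper is that, in dimensions two and three, solutions of the compressible Navier-Stokes-Korteweg system with a double-well free energy converge to the flow of two incompressible viscous fluids with surface tension when the thickness of the interface tends to $0$. The convergence holds for well-prepared data, with an algebraic rate, as long as the limit flow is smooth. The two phases have different densities and may have different viscosities. We assume no convergence of the energies, no pointwise bound on the density and no relation between viscosity and capillarity. Two estimates make this possible. The first extracts the equipartition of the interfacial energy from the momentum equation. The second is a Besov estimate for the tangential derivatives of the phase error, which handles the jump of the viscosity.

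We also show that the class of solutions for which convergence is proved contains a global solution for all data of finite energy.
\end{abstract}

\section{Introduction}

\subsection{Presentation of the two models}

A liquid and its vapour can be described in two ways. We work on the unit torus $\T$, $d\in\{2,3\}$. In the \textit{sharp interface model} the phases fill open sets $\Omega^{\pm}(t)$ separated by a closed hypersurface $\Gamma(t)$, whose unit normal $n$ points into $\Omega^{+}(t)$. They have constant densities $0<\rho_-<\rho_+$ and viscosities $\mu_\pm>0$, and
\begin{equation}\label{TP}
\left\{
\begin{array}{ll}
\rho_\pm(\partial_tU^\pm+U^\pm\cdot\nabla U^\pm)=\dv\Sigma^\pm,\quad \dv U^\pm=0&\text{in }\Omega^\pm(t),\\[2pt]
{}[U]=0,\quad [\Sigma]n=\sigma(\dv n)n,\quad V_\Gamma=U^\pm\cdot n&\text{on }\Gamma(t).
\end{array}\right.
\end{equation}
Here $\Sigma^\pm=2\mu_\pm\mathbb DU^\pm-P^\pm I$, $\mathbb D$ is the symmetric gradient, $[g]=g^+-g^-$, $V_\Gamma$ is the normal velocity of $\Gamma$ and $\sigma>0$ is the surface tension.

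In the \textit{diffuse interface model} of van der Waals and Korteweg (see \cite{DuS}) there is a single compressible fluid, whose density goes from $\rho_-$ to $\rho_+$ across a layer of thickness $\eps$. It obeys the Navier-Stokes-Korteweg system (NSK for short)
\begin{equation}\label{NSK}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\[2pt]
\partial_t(\rho u)+\dv(\rho u\otimes u)-\dv\mathbb S(\rho,\nabla u)+\eps^{-1}\nabla p(\rho)=\eps\dv\mathbb K,\\[2pt]
(\rho,\rho u)_{|t=0}=(\rho_0,\rho_0u_0),
\end{array}\right.
\end{equation}
with
\[
\mathbb S=2\mu(\rho)\mathbb Du+\lambda(\rho)(\dv u)I,\qquad
\mathbb K=\Big(\rho\dv(\kappa\nabla\rho)+\tfrac12(\kappa-\rho\kappa')|\nabla\rho|^2\Big)I-\kappa\nabla\rho\otimes\nabla\rho .
\]
The capillarity $\kappa=\kappa(\rho)$ is positive. The pressure $p=\rho W'-W$ derives from a free energy $W$ with two wells $\rho_\pm$. The powers of $\eps$ in \eqref{NSK} are those for which the layer keeps an energy of order one as the capillarity vanishes.

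Burtea and Haspot \cite{BH} asked whether flows with a discontinuous density, in which the interfaces can be followed, are limits of capillary flows. They studied this question in one dimension, where an interface is a point and has no curvature. In higher dimensions, where surface tension acts, it leads to two questions.
\begin{enumerate}
\item[Q1] Does \eqref{NSK} have global solutions for large data and general $\mu,\lambda,\kappa$, in a class where the limit $\eps\to0$ can be studied?
\item[Q2] Do these solutions converge to the solution of \eqref{TP}, with the Young-Laplace law on the interface?
\end{enumerate}
We answer Q1 in a class of dissipative solutions. We answer Q2 for every solution of this class with well-prepared data, on any time interval on which \eqref{TP} has a smooth solution. The proof uses a relative energy $E$ of the type introduced in \cite{FH,FLS}. Two terms in its evolution are not bounded by $E$.

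The first comes from the flow stretching the transition layer. It is linear in the \textit{discrepancy} $\frac\eps2\kappa|\nabla\rho|^2-\frac1\eps W(\rho)$, which at a fixed time is only $O(\sqrt E)$. Allen-Cahn and Cahn-Hilliard fluids have a relaxation term that restores the profile of the layer, and the expected limit can fail when that term is too weak \cite{AL,A}. System \eqref{NSK} has no such term. We show that \textit{the momentum equation itself controls the time integral of the discrepancy}. For this we test it with a nonlinear and nonlocal function of the density, built from the flow of the ordinary differential equation for the planar profile.

The second term appears when $\mu_+\ne\mu_-$. Then $\nabla U$ jumps across $\Gamma$, whereas $\nabla u$ changes across the diffuse layer, which lies at a slightly different place. As in \cite{FH}, we add a corrector to $U$. Ours is given by a Fourier multiplier, and its properties follow from \textit{a bound in $B^{-1/2}_{2,\infty}$ for the tangential derivatives of the phase error}. No description of the layer as a graph is needed.

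\subsection{A short review of earlier work}

\subsubsection{The Navier-Stokes-Korteweg system}

\paragraph{Existence.} Strong solutions for short times or small data were constructed in \cite{DD}. The large-data theory in several dimensions relies on viscosities satisfying the Bresch-Desjardins relation: see \cite{BDL,AS} for weak solutions and \cite{HMZ,GHMZ} for the recent global strong solutions. The underlying entropy controls a gradient of the density in $L^2$, so it cannot stay bounded when a jump forms.

\paragraph{Vanishing capillarity.} For a monotone pressure, the limit towards smooth Navier-Stokes flows is treated in \cite{BYZ,LWZ}. In one dimension, discontinuous densities are considered in \cite{BH}, and the joint limit of vanishing viscosity and capillarity in \cite{CH,GL}. No surface tension survives in these regimes.

\paragraph{The sharp interface limit.} Interface conditions for two-phase Korteweg fluids were derived, for equilibria or by formal expansions, in \cite{HKK,DGKR}. The closest result to ours is due to Abels, Daube, Kraus and Kr\"oner \cite{ADKK,Da}. They pass to the limit by compactness, \textit{assuming that the interfacial energies converge} to that of the limit interface. We know of no earlier convergence theorem for \eqref{NSK} without an assumption of this kind.

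\subsubsection{Incompressible two-phase flows}

Local regular solutions of the two-phase problem with surface tension were obtained in \cite{DS,PS}. Fischer and Hensel \cite{FH} proved weak-strong uniqueness for it, with different densities and viscosities. We borrow from them the calibrating field $\xi$, the weighted volume error and the idea of compensating the jump of $\nabla U$. The diffuse form of their functional is due to Fischer, Laux and Simon \cite{FLS} and rests on the Modica-Mortola inequality \cite{M}. It was applied to the incompressible Navier-Stokes/Allen-Cahn system by Hensel and Liu \cite{HL}, and by Abels, Fischer and Moser \cite{AFM}. The latter obtain \eqref{TP} with equal densities and equal viscosities when the mobility does not vanish too fast. They control the discrepancy through the Allen-Cahn dissipation, which \eqref{NSK} lacks.

\subsection{Main results}

\subsubsection{Assumptions on the coefficients}

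We suppose that $W\ge0$ is smooth on $(0,\infty)$, that $W$ and $p$ are continuous on $[0,\infty)$, and that
\begin{gather}
\{W=0\}=\{\rho_-,\rho_+\},\qquad W''(\rho_\pm)>0,\tag{H1}\label{H1}\\
\rho^2+|p(\rho)|\le CW(\rho)\le C'\rho^5\quad\text{for large }\rho.\tag{H2}\label{H2}
\end{gather}
The functions $\mu,\lambda,\kappa$ are smooth on $[0,\infty)$ and
\begin{equation}
\mu,\ \lambda,\ \kappa,\ \rho\kappa'\ \text{are bounded},\qquad\inf\mu>0,\qquad\inf\kappa>0,\qquad2\mu+d\lambda\ge0.\tag{H3}\label{H3}
\end{equation}
The van der Waals energy below the critical temperature fits this framework after subtracting the common tangent and modifying it at large densities. The constants in \eqref{TP} are
\[
\mu_\pm=\mu(\rho_\pm),\qquad\sigma=\int_{\rho_-}^{\rho_+}\sqrt{2\kappa W}\,d\rho .
\]

\subsubsection{Dissipative solutions}

We write $(\nabla\varphi)_{kl}=\partial_l\varphi_k$, $D_b=\partial_t+b\cdot\nabla$ and $\|\cdot\|_q=\|\cdot\|_{L^q(\T)}$. Integrals without a domain are over $\T$. The energy, and the weak form of the force $\eps\dv\mathbb K-\eps^{-1}\nabla p$, are
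\begin{align*}
\mathcal E&=\int\frac12\rho|u|^2+\frac\eps2\kappa|\nabla\rho|^2+\frac1\eps W,\\
\mathcal K(\varphi)&=\int\eps\kappa\,\nabla\rho\otimes\nabla\rho:\nabla\varphi+\Big(\frac p\eps+\frac\eps2(\rho\kappa)'|\nabla\rho|^2\Big)\dv\varphi+\eps\rho\kappa\,\nabla\rho\cdot\nabla\dv\varphi .
\end{align*}
A field $\varphi$ is \textit{admissible} if $\varphi,\nabla\varphi,\nabla\dv\varphi\in L^\infty((0,T)\times\T)$ and $\partial_t\varphi\in L^2(0,T;L^\infty)$. Let $C_0=2+\sqrt d\,\sup|(\rho\kappa)'/\kappa|$.

\begin{definition}\label{def}
A pair $(\rho,u)$ with $0\le\rho\in L^\infty(0,T;H^1)\cap C([0,T];L^2)$, $u\in L^2(0,T;H^1)$ and $\rho u\in C_w([0,T];L^1)$ is a dissipative solution of \eqref{NSK} if it takes the initial data, satisfies the mass equation, has a nonnegative energy defect
\[
\Df(t):=\mathcal E(0)-\mathcal E(t)-\int_0^t\!\!\int\mathbb S:\nabla u\ge0\quad\text{for a.e. }t,
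\]
and if, for all admissible $\varphi$ and all $t_1<t_2$,
\begin{equation}\label{weak}
\left|\Big[\int\rho u\cdot\varphi\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\Big(\int(\rho u\cdot D_u\varphi-\mathbb S:\nabla\varphi)+\mathcal K(\varphi)\Big)dt\right|\le C_0\|\nabla\varphi\|_{L^\infty_{t,x}}\int_{t_1}^{t_2}\Df\,dt .
\end{equation}
\end{definition}

This notion is modelled on \cite{FGSW,EL}. By mollification it suffices to check \eqref{weak} for smooth $\varphi$. Hence every classical solution is a dissipative solution, and so is every distributional solution with the above regularity that satisfies the energy inequality.

\subsubsection{The relative energy}

We fix a \textit{smooth solution} of \eqref{TP} on $[0,T]$. This means that $\Gamma(t)$ is a smooth family of smooth closed embedded hypersurfaces, and that $U^\pm,P^\pm$ extend to smooth functions on $[0,T]\times\T$. The extensions define $\Sigma^\pm$ and the brackets $[\,\cdot\,]$ everywhere. Let $\chi$ be the indicator function of $\Omega^+$, and let $(\bar\rho,U,\Sigma)$ equal $(\rho_\pm,U^\pm,\Sigma^\pm)$ in $\Omega^\pm$. The field $U$ is Lipschitz and divergence free.

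Let $\zeta$ be the signed distance to $\Gamma(t)$, positive in $\Omega^+$. Choose $\ell>0$ such that normal coordinates are smooth on $\{|\zeta|\le2\ell\}$, and put $n=\nabla\zeta$ there. Fix $\eta\in C_c^\infty((-\ell,\ell);[0,1])$ with $\eta(\tau)=1-\tau^2$ near $0$ and $\eta(\tau)<1$ for $\tau\ne0$. Set $\xi=\eta(\zeta)n$. Finally, let $\theta$ be a smooth function equal to $\zeta$ near $\Gamma$, with $\pm\theta>0$ in $\Omega^\pm$.

Define $s(\rho)=\sqrt{2W/\kappa}$ on $[\rho_-,\rho_+]$ and $s=0$ elsewhere. By \eqref{H1}, $s$ is smooth on $[\rho_-,\rho_+]$ and has simple zeros at $\rho_\pm$. Put
\[
\psi(\rho)=\int_{\rho_-}^\rho\kappa s,\qquad\chi_\eps=\frac{\psi(\rho)}\sigma\in[0,1],\qquad f=\chi_\eps-\chi,\qquad r=\eps\nabla\rho-s(\rho)\xi .
\]
We denote by $W_o,p_o$ the products of $W,p$ with the indicator function of $\{\rho\notin[\rho_-,\rho_+]\}$. Then
\begin{equation}\label{e}
e:=\frac\eps2\kappa|\nabla\rho|^2+\frac W\eps-\xi\cdot\nabla\psi=\frac1\eps\Big(\frac\kappa2|r|^2+\frac\kappa2(1-|\xi|^2)s^2+W_o\Big)\ge0 .
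\end{equation}
The relative energy is
\[
E=\int\Big(\frac12\rho|u-U|^2+e\Big)+\Ev+\Df,\qquad\Ev=\int|f||\theta|=-\int f\theta .
\]
Since $\Df(0)=0$, the number $E(0)$ depends only on the data.

\subsubsection{Statement of the main results}

We assume \eqref{H1}--\eqref{H3} throughout. The first theorem answers Q1.

\begin{theorem}\label{T1}
Let $\eps>0$, $0\le\rho_0\in H^1$, $\rho_0\not\equiv0$ and $\sqrt{\rho_0}u_0\in L^2$. Then there is a pair $(\rho,u)$ which is a dissipative solution of \eqref{NSK} on $[0,T]$ for every $T>0$.
\end{theorem}

Our main result is the following stability estimate.

\begin{theorem}\label{T2}
Consider a smooth solution of \eqref{TP} on $[0,T]$. There exist $\eps_0,\gamma,C>0$, depending only on this solution and on $W,\mu,\lambda,\kappa$, such that for $\eps\le\eps_0$ every dissipative solution of \eqref{NSK} with $E(0)\le1$ satisfies
\[
\operatorname*{ess\,sup}_{0\le t\le T}E(t)+\int_0^T\|u-U\|_{H^1}^2\,dt\le C\big(E(0)+\eps\big)^\gamma .
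\]
\end{theorem}

It gives the answer to Q2.

\begin{theorem}\label{T3}
Consider a smooth solution of \eqref{TP} on $[0,T]$. There are smooth data with $\rho_-\le\rho_0^\eps\le\rho_+$ and $E(0)\le C\eps^2$. For any data such that $E(0)\to0$ and any corresponding dissipative solutions,
\[
\rho^\eps\to\bar\rho\ \text{ and }\ \sqrt{\rho^\eps}(u^\eps-U)\to0\ \text{ in }L^\infty(0,T;L^2),\qquad u^\eps\to U\ \text{ in }L^2(0,T;H^1).
\]
Moreover, in the dual of $C^1(\T)$ and uniformly for a.e. $t\in[0,T]$,
\[
\frac\eps2\kappa|\nabla\rho^\eps|^2+\frac{W(\rho^\eps)}\eps\to\sigma\mathcal H^{d-1}|_{\Gamma(t)},\qquad\eps\kappa\nabla\rho^\eps\otimes\nabla\rho^\eps\to\sigma\,n\otimes n\,\mathcal H^{d-1}|_{\Gamma(t)} .
\]
All the errors are $O((E(0)+\eps)^{\gamma/4})$.
\end{theorem}

\begin{remark}
The convergence of the energies, which is the hypothesis of \cite{ADKK}, is here a conclusion. The limit flow may be large and the ratios $\rho_+/\rho_-$ and $\mu_+/\mu_-$ are arbitrary. The solutions of \eqref{NSK} may contain vacuum.
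\end{remark}

\begin{remark}
We do not claim that the solutions of Theorem \ref{T1} have zero defect for fixed $\eps$. Theorem \ref{T2} shows that the defect vanishes in the limit. The exponent $\gamma$ given by the proof decreases exponentially with $T$, and nothing is asserted after a singularity of \eqref{TP}.
\end{remark}

\section{Proof of the main results}

The plan is as follows. Theorem \ref{T1} is proved in Section \ref{sEx}, and the elementary bounds are collected in Section \ref{sBasic}. Section \ref{sPhase} contains the Besov estimate, which is used in Section \ref{sCorr} to correct $U$. The discrepancy is estimated in Section \ref{sDisc}. These ingredients are combined in Section \ref{sRel}.

We use two standard inequalities. The trace-free part $\mathbb D^0v$ of $\mathbb Dv$ satisfies $\int|\mathbb D^0v|^2=\frac12\|\nabla v\|_2^2+(\frac12-\frac1d)\|\dv v\|_2^2$. Hence, by \eqref{H3} and Poincar\'e's inequality,
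\begin{equation}\label{korn}
\|\nabla v\|_2^2\le C\int\mathbb S(\rho,\nabla v):\nabla v,\qquad\|v\|_{H^1}^2\le C\Big(\|\nabla v\|_2^2+\int\rho|v|^2\Big).
\end{equation}
The second constant depends on an upper bound for $\|\rho\|_2$ and a positive lower bound for $\int\rho$.

\subsection{Global existence of dissipative solutions}\label{sEx}

\textit{Proof of Theorem \ref{T1}.} Let $X_m$ be the space of vector fields that are trigonometric polynomials of degree at most $m$. Choose smooth $\rho_{0,m}>0$ and $u_{0,m}\in X_m$ such that $\rho_{0,m}\to\rho_0$ in $H^1$ and $\sqrt{\rho_{0,m}}u_{0,m}\to\sqrt{\rho_0}u_0$ in $L^2$.

For $u\in C([0,T'];X_m)$, the method of characteristics gives a smooth positive solution of the mass equation. In each $C^k$ norm it is a locally Lipschitz function of $u$, with constant $O(T')$. The contraction principle therefore gives, for small $T'$, a solution $(\rho_m,u_m)$ of the mass equation and of the momentum equation tested against $X_m$.

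The mass equation gives $\mathcal K(u_m)=-\frac d{dt}\int(\frac\eps2\kappa|\nabla\rho_m|^2+\frac1\eps W)$, so testing with $u_m$ yields the energy equality. By \eqref{korn}, $u_m$ is bounded in $L^2(0,T;H^1)$. For fixed $m$ this bounds $1/\rho_m$ and all spatial derivatives of $\rho_m$ on bounded time intervals. The kinetic energy then bounds $u_m(t)$ in $X_m$, so the solution is global.

Now let $m\to\infty$, along subsequences. The densities are bounded in $L^\infty(0,T;H^1)$ and Lipschitz in time with values in $W^{-1,1}$. Thus $\rho_m\to\rho$ in $C([0,T];L^5)$, and $W(\rho_m)$, $p(\rho_m)$ converge in $L^1$ by \eqref{H2}. Also $u_m\rightharpoonup u$ in $L^2(0,T;H^1)$. The momenta are bounded in $L^\infty(0,T;L^{12/7})$ and each of their Fourier coefficients is equicontinuous in time. They therefore converge to $\rho u$ in $C_w([0,T];L^{12/7})$, hence in $C([0,T];H^{-1})$. It follows that $\rho_mu_m\otimes u_m\to\rho u\otimes u$ in distributions.

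Finally, $g_m=\sqrt{\kappa(\rho_m)}\nabla\rho_m$ converges weakly in $L^2_{t,x}$ to $g=\sqrt{\kappa(\rho)}\nabla\rho$. Integrate the energy equality over $(t_1,t_2)$ and use the lower semicontinuity of the kinetic energy and of the dissipation. This gives
\[
\frac\eps2\limsup_{m\to\infty}\int_{t_1}^{t_2}\!\!\int|g_m-g|^2\le\int_{t_1}^{t_2}\Df\,dt ,
\]
so $\Df\ge0$. In the momentum equation, every term passes to the limit except the part of $\mathcal K(\varphi)$ that is quadratic in $g_m$. Its coefficients converge boundedly almost everywhere, so the error in the limit is at most $\frac\eps2C_0\|\nabla\varphi\|_{L^\infty_{t,x}}\limsup\iint|g_m-g|^2$. This proves \eqref{weak} for trigonometric polynomials, and by approximation for all admissible fields. $\Box$

\subsection{Basic estimates and some properties of the limit flow}\label{sBasic}

From now on $(\rho,u)$ is a dissipative solution with $E(0)\le1$, $\eps$ is small, and $C$ is as in Theorem \ref{T2}. Let $\mathcal I\subset[0,T]$ be a set of full measure, containing $0$, on which $\Df\ge0$ and the weakly continuous momentum equals $\rho(t)u(t)$. We fix an integer $N\ge1$, to be chosen at the very end, such that
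\begin{equation}\label{N}
\delta:=2^{-N}\ge\sqrt\eps,\qquad\text{and we put}\quad Y=E+\delta .
\end{equation}
\textit{No constant depends on $N$ or $\eps$.} Note that $N^2\eps\le C\delta$ and $N\sqrt\eps\le C\eps^{1/4}$.

We have $|\int\xi\cdot\nabla\psi|=|\int\psi\dv\xi|\le C$, so $E(0)\le1$ implies $\mathcal E(0)\le C$. By \eqref{H1} and \eqref{H2},
\begin{equation}\label{wells}
\min_\pm|\rho-\rho_\pm|\le C\sqrt W,\qquad|p|\le C(\sqrt W+W).
\end{equation}
In particular $\int\rho\ge\rho_-/2$. The energy inequality and \eqref{korn} now give
\begin{equation}\label{basic}
E+\frac1\eps\int W+\eps\|\nabla\rho\|_2^2+\|\nabla\psi\|_1+\|\rho\|_2+\|\sqrt\rho u\|_2\le C,\qquad\int_0^T\|u\|_{H^1}^2\le C .
\end{equation}
Thus any Lipschitz function of $\rho$ that vanishes at $\rho_\pm$ is $O(\sqrt\eps)$ in $L^2$. The same holds for a bounded, locally Lipschitz one. From $\rho\le\rho_++C\sqrt W$ we also get
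\begin{equation}\label{rhog}
\int\rho|g|^2\le C\|g\|_2^2+C\eps\|g\|_\infty^2 .
\end{equation}
Since $\theta^2\le C(1-|\xi|^2)$, identity \eqref{e} yields
\begin{equation}\label{coer}
|r|^2+\theta^2s^2+W_o\le C\eps e,\qquad\frac{\kappa s^2}{2\eps}\le e+\xi\cdot\nabla\psi .
\end{equation}
Finally, $\partial_t\rho=-u\cdot\nabla\rho-\rho\dv u$ belongs to $L^2(0,T;L^{3/2})$. The chain rule therefore gives, for $b\in C^1$ with bounded derivative,
\begin{equation}\label{ren}
D_ub(\rho)=-\rho b'(\rho)\dv u .
\end{equation}

We attach to the limit flow the smooth quantities
\[
B=U^-,\quad\alpha=n\cdot(\nabla U^-)n,\quad a=\eta(\zeta)(I-n\otimes n)[\nabla U]n,\quad A=a\otimes\xi,\quad Q=[\Sigma]-\sigma(\dv\xi)I .
\]
The function $\alpha$, which is only needed on the support of $\xi$, is the rate at which the flow stretches the layer. Observe that $a\cdot\xi=0$ everywhere.

\begin{lemma}\label{geo}
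Almost everywhere we have $\big|D_U|\xi|^2\big|\le C\theta^2$ and
\[
|D_U\theta|+\big|\nabla|\xi|^2\big|+|U-B|+|A-[\nabla U]|+|Q\xi|+\big|D_U\xi+(\nabla U)^T\xi-\alpha\xi\big|\le C|\theta| .
\]
\end{lemma}

\textit{Proof.} Each term of the displayed inequality is the modulus of a function that is smooth up to $\Gamma$ on both sides. It suffices to check that these functions vanish on $\Gamma$. For the first three this follows from the kinematic condition, from $\eta'(0)=0$ and from $[U]=0$. For $Q\xi$ it is the stress condition in \eqref{TP}.

Tangential derivatives of $[U]$ vanish on $\Gamma$. Hence $[\nabla U]=[\nabla U]n\otimes n$ there, and $n\cdot[\nabla U]n=[\dv U]=0$. So $A=[\nabla U]$ and $n\cdot(\nabla U^\pm)n=\alpha$ on $\Gamma$.

Next, $D_{U^\pm}\zeta$ vanishes on $\Gamma$, so its gradient $D_{U^\pm}n+(\nabla U^\pm)^Tn$ is normal there. Its normal component is $\alpha$, which treats the last term. Finally, $D_U|\xi|^2=2\eta\eta'(\zeta)D_U\zeta=O(\zeta^2)$. $\Box$

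\subsection{Bounds for the phase error}\label{sPhase}

We write $\|g\|_*^2=\eps^{-1}\int s^2|g|^2$. This seminorm plays the role of the $L^2$ norm on the diffuse interface.

\begin{lemma}\label{trace}
For $g\in H^1$, supposed bounded in \eqref{tr2},
\begin{align}
\int|f||g|&\le C\Ev^{1/2}\|g\|_2^{1/2}\|g\|_{H^1}^{1/2},\label{tr1}\\
\|g\|_*^2&\le C\|g\|_2\|g\|_{H^1}+CE\|g\|_\infty^2 .\label{tr2}
\end{align}
\end{lemma}

\textit{Proof.} Recall that $|f|\le1$. The region $\{|\zeta|\ge\ell\}$ contributes at most $C\Ev^{1/2}\|g\|_2$ to \eqref{tr1}. On each normal segment $\{y+\tau n(y):|\tau|<\ell\}$, $y\in\Gamma$, we have
\[
\Big(\int|f|\,d\tau\Big)^2\le4\int|f||\tau|\,d\tau,\qquad\sup_\tau|g|^2\le C\int(|g|^2+|g||\nabla g|)\,d\tau .
\]
The Cauchy-Schwarz inequality on $\Gamma$ gives \eqref{tr1}. For \eqref{tr2}, multiply the second inequality of \eqref{coer} by $|g|^2$ and use $\int|g|^2\xi\cdot\nabla\psi=-\int\psi\dv(|g|^2\xi)$. $\Box$

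\medskip
Let $(\Delta_j)_{j\ge0}$ be a smooth inhomogeneous Littlewood-Paley decomposition and let $S_N=\sum_{j\le N}\Delta_j$, see \cite{BCD}. Consider the tangential derivatives $X_{kl}=\xi_k\partial_l-\xi_l\partial_k$.

\begin{proposition}\label{besov}
Let $h=\phi f$ or $h=\phi X_{kl}f$, where $\phi$ is a fixed smooth function. Then
\[
\|\Delta_jh\|_\infty\le C2^j,\qquad\|\Delta_jh\|_2\le C2^{j/2}\sqrt E,\qquad\|h\|_{H^{-1}}\le C\sqrt E .
\]
\end{proposition}

\textit{Proof.} The first bound follows from $|f|\le1$. Since $\xi=n$ on $\Gamma$, we have $X_{kl}\chi=0$. As $\nabla\psi=\eps^{-1}\kappa s(r+s\xi)$, it follows that
\[
X_{kl}f=\frac{\kappa s}{\sigma\eps}(\xi_kr_l-\xi_lr_k).
\]
Hence $|\int\phi(X_{kl}f)g|\le C\sqrt E\|g\|_*$ by \eqref{coer}. With Lemma \ref{trace} we obtain, for both types of $h$,
\[
\Big|\int hg\Big|\le C\sqrt E\,\|g\|_2^{1/2}\|g\|_{H^1}^{1/2}+CE\|g\|_\infty .
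\]
Take $g=\Delta_j\Delta_jh$. Then $\|\Delta_jh\|_2^2\le C2^{j/2}\sqrt E\|\Delta_jh\|_2+C2^jE$, which is the second bound. The third follows by summing over $j$. $\Box$

\subsection{A corrector for the jump of the viscosity}\label{sCorr}

Let $\mathbb P$ be the Leray projector. We define
\begin{equation}\label{defw}
M=fA,\qquad w=S_N\mathbb P\Delta^{-1}\dv M,\qquad V=U+w,\qquad v=u-V .
\end{equation}
The effect of $w$ is to move the jump of $\nabla U$ from $\Gamma$ to the diffuse layer. Note that $\dv V=0$ and $\dv v=\dv u$.

\begin{proposition}\label{propw}
The field $w$ is admissible, and
\begin{gather}
\|w\|_2^2\le C\Ev,\qquad\|w\|_{H^1}^2\le C\sqrt E,\qquad\|w\|_\infty\le C,\qquad\|\nabla w\|_\infty\le CN,\label{w1}\\
\|\nabla w-fA\|_2^2\le CY,\label{w2}\\
\|w\|_*+\|(\nabla w)^T\xi\|_*\le CN\sqrt Y,\qquad\int|f||w|\le CNE,\label{w3}\\
\|D_Bw\|_2\le C(\sqrt E+\|v\|_{H^1}),\qquad\|D_Bw\|_3\le C\eps^{-1/4}(1+\|u\|_{H^1}).\label{w4}
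\end{gather}
\end{proposition}

\textit{Proof.} \textit{Step 1: structure of the gradient.} Put $h_{ikl}=\partial_kM_{il}-\partial_lM_{ik}$. It is the sum of $a_iX_{lk}f$ and of $f$ times a smooth function, so Proposition \ref{besov} applies to it. Let $Z^0_{ik}=\sum_l\Delta^{-1}\partial_lh_{ikl}$. Then $\nabla\Delta^{-1}\dv M=M-\int M+Z^0$. Since $\operatorname{tr}M=0$, the divergence of $\Delta^{-1}\dv M$ is $\operatorname{tr}Z^0$. Therefore
\[
\nabla w=S_NM+Z,\qquad Z=S_N\big(Z^0-\nabla^2\Delta^{-1}\operatorname{tr}Z^0\big)-\int M .
\]
Apart from the constant $\int M=O(\sqrt E)$, the fields $Z$ and $w$ are obtained from $h$ and $M$ by multipliers of order $-1$. Proposition \ref{besov} gives
\begin{equation}\label{blocks}
\|\Delta_jZ\|_2+\|\Delta_jw\|_2\le C2^{-j/2}\sqrt E,\qquad\|\Delta_jZ\|_\infty+2^j\|\Delta_jw\|_\infty\le C,
\end{equation}
and at most $CN$ of these blocks are nonzero.

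\textit{Step 2: estimates at fixed time.} By \eqref{tr1}, $\|M\|_{H^{-1}}^2\le C\Ev$ and $\|M\|_2^2\le C\|f\|_1\le C\sqrt E$. With \eqref{blocks} this proves \eqref{w1}.

By \eqref{basic}, $M$ is bounded in $BV\cap L^\infty$, so $\|S_NM-M\|_2^2\le C\delta$. Also $\|Z\|_2^2\le CE$. This proves \eqref{w2}.

By \eqref{blocks} and Lemma \ref{trace},
\[
\|\Delta_jZ\|_*+\|\Delta_jw\|_*\le C\sqrt E,\qquad\int|f||\Delta_jw|\le CE .
\]
Moreover $M^T\xi=0$ and $\xi$ is Lipschitz, so $|(S_NM)^T\xi|\le C\delta$. As $\|1\|_*\le C$, summing over $j$ gives \eqref{w3}.

\textit{Step 3: the time derivative.} From \eqref{ren} and $\partial_t\chi+\dv(\chi U)=0$ we get
\[
D_Bf=-f\dv B-\dv\big(\chi_\eps(v+w)+f(U-B)\big)+\sigma^{-1}(\psi-\rho\psi')\dv v .
\]
The function $\psi-\rho\psi'$ is bounded, and $\|f(U-B)\|_2^2\le C\Ev$ by Lemma \ref{geo}. Hence $\|D_BM\|_{H^{-1}}\le C(\sqrt E+\|v\|_{H^1})$.

Let $m$ be the symbol of $\mathcal T=S_N\mathbb P\Delta^{-1}\dv$. Uniformly in $N$, it satisfies $|m(k)-m(l)|\le C\langle k-l\rangle^2\langle l\rangle^{-2}$ for $k,l\in\mathbb Z^d$. The $k$-th Fourier coefficient of $B\cdot\nabla\mathcal TM-\mathcal T(B\cdot\nabla M)$ is thus bounded by
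\[
C\sum_l\langle k-l\rangle^2|\hat B(k-l)|\,\langle l\rangle^{-1}|\hat M(l)| .
\]
Since $B$ is smooth, this commutator is bounded in $L^2$ by $C\|M\|_{H^{-1}}$. The first part of \eqref{w4} follows.

Finally, $\|\partial_tw\|_2\le C\|\partial_tM\|_{H^{-1}}\le C(1+\|u\|_{H^1})$. Bernstein's inequality shows that $w$ is admissible and that $\|\partial_tw\|_3\le C2^{N/2}\|\partial_tw\|_2$. Since $|B\cdot\nabla w|\le CN$ and $2^{N/2}\le\eps^{-1/4}$, the second part of \eqref{w4} follows. $\Box$

\section{Estimate of the discrepancy}\label{sDisc}

The stretching of the layer will produce the term
\[
\Xi(t)=\frac1\eps\int\alpha\,\kappa s\,r\cdot\xi .
\]
Up to $O(e)$, the function $\eps^{-1}\kappa s\,r\cdot\xi$ is the discrepancy $\frac\eps2\kappa|\nabla\rho|^2-\frac1\eps W$. The Cauchy-Schwarz inequality gives only $|\Xi|\le C\sqrt E$. The following bound is the central estimate of the paper.

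\begin{proposition}\label{disc}
For $t_1<t_2$ in $\mathcal I$,
\[
\Big|\int_{t_1}^{t_2}\Xi\,dt\Big|\le CN\int_{t_1}^{t_2}Y\,dt+C\eps^{1/4}.
\]
\end{proposition}

We shall construct a small field $z$ with $\mathcal K(z)=\Xi+O(NY)$ and insert it in \eqref{weak}. Testing the momentum equation with a function of the density is a classical device for compressible flows \cite{L,BDL}. Here the function is dictated by the profile of the layer.

On $\{|\zeta|<2\ell\}$ put $\beta=\alpha\eta(\zeta)$ and $\tilde r=\eps\nabla\rho-sn=r-(1-\eta)sn$. Since $(1-\eta)^2\le1-\eta\le1-|\xi|^2$, we have
\begin{equation}\label{rt}
|\tilde r|^2\le C\eps e,\qquad\Xi=\frac1\eps\int\beta\kappa s\,\tilde r\cdot n+O(E).
\end{equation}

\subsection{Construction of the test function}

Define $G$ on $[\rho_-,\rho_+]$ by $G''=1/(s+\delta)$ and $G(\rho_-)=G'(\rho_-)=0$. Set
\[
F_0=G/\rho,\qquad F_1=sF_0',\qquad F_2=sF_1' ,
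\]
and extend $F_0,F_1,F_2$ continuously by constants outside $[\rho_-,\rho_+]$. Thus $F_1=F_2=0$ there. The zeros of $s$ are simple, so $|G|+|G'|\le CN$ and $|sG''|+|s^2G'''|\le C$. Consequently
\begin{equation}\label{F}
\|F_i\|_{W^{1,\infty}(0,\infty)}\le CN\quad(i=0,1,2),\qquad|F_1|\le CNs .
\end{equation}
We take $s'=0$ outside $(\rho_-,\rho_+)$. On this interval $2sF_1-\rho s'F_1+\rho F_2=s^2(\rho F_0)''$. Hence, for all $\rho$,
\begin{equation}\label{ode}
2sF_1-\rho s'F_1+\rho F_2=s-\frac{\delta s}{s+\delta}.
\end{equation}

The field $\eps\beta F_0(\rho)n$ would produce the right linear term, but it is not Lipschitz. We smooth it at scale $\eps$ in a way that leaves exact profiles unchanged. Let $q$ be the flow of the profile equation:
\[
\partial_\tau q(\tau,\rho)=s(q(\tau,\rho)),\qquad q(0,\rho)=\rho .
\]
Then $\partial_\tau F_i(q)=F_{i+1}(q)$ for $i=0,1$. Let $J\ge0$ be a smooth function of integral $1$ supported in the unit ball. For any kernel $K$, write $K_\eps=\eps^{-d}K(\cdot/\eps)$. For $|\zeta(x)|<\ell$ and $|x-y|\le\eps<\ell$ we set, omitting the time variable,
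\[
\varrho(x,y)=q\Big(\frac{\zeta(x)-\zeta(y)}\eps,\rho(y)\Big),\qquad\Phi(x)=\int J_\eps(x-y)F_0(\varrho(x,y))\,dy,\qquad z=\eps\beta\Phi n .
\]
Thus $\varrho(x,y)$ is the value at $x$ of the exact profile that takes the value $\rho(y)$ at $y$.

\begin{lemma}\label{lemz}
The field $z$ is admissible and $|\Phi|\le CN$. There is a function $\omega$ with $0\le\omega\le1$ and $\|\omega\|_2^2\le C\eps Y$ such that
\begin{equation}\label{z1}
\nabla z=\beta F_1(\rho)\,n\otimes n+O(N\omega),\qquad\eps\nabla\dv z=\beta F_2(\rho)\,n+O(N\omega).
\end{equation}
Moreover,
\begin{equation}\label{z2}
\|D_uz\|_2\le CN\eps(1+\|u\|_{H^1}).
\end{equation}
\end{lemma}

\textit{Proof.} Let $x_\tau=y+\tau(x-y)$ for $0\le\tau\le1$. For almost every $(x,y)$,
\[
\frac d{d\tau}\varrho(x_\tau,y)=s(\varrho(x_\tau,y))\,n(x_\tau)\cdot\frac{x-y}\eps,\qquad\frac d{d\tau}\rho(x_\tau)=\big(s(\rho)n+\tilde r\big)(x_\tau)\cdot\frac{x-y}\eps .
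\]
The two functions agree at $\tau=0$ and $s$ is Lipschitz. Gronwall's lemma gives
\[
|\varrho(x,y)-\rho(x)|\le C\int_0^1|\tilde r(x_\tau)|\,d\tau .
\]
Let $R(x)$ be the mean of $|\varrho(x,y)-\rho(x)|$ over $\{|y-x|\le\eps\}$. By Minkowski's inequality and \eqref{rt}, $\int_{|\zeta|<\ell}R^2\le C\eps E$. We take $\omega=\min(1,R+\eps)$ on $\{|\zeta|<\ell\}$ and $\omega=0$ elsewhere.

Differentiating in $x$, with $n=n(x)$, we find
\begin{align*}
\eps\nabla\Phi&=\int(\nabla J)_\eps F_0(\varrho)+J_\eps F_1(\varrho)\,n\;dy,\\
\eps^2\nabla^2\Phi&=\int(\nabla^2J)_\eps F_0(\varrho)+\big((\nabla J)_\eps\otimes n+n\otimes(\nabla J)_\eps+\eps J_\eps\nabla n\big)F_1(\varrho)+J_\eps F_2(\varrho)\,n\otimes n\;dy .
\end{align*}
By \eqref{F}, these expressions and $\Phi$ are $O(N)$. Replacing $\varrho(x,y)$ by $\rho(x)$ changes them by $O(NR)$. The derivatives of $J$ have integral zero, so
\[
\eps\nabla\Phi=F_1(\rho)n+O(N\omega),\qquad\eps^2\nabla^2\Phi=F_2(\rho)\,n\otimes n+O(N\omega).
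\]
The terms of $\nabla z$ and $\eps\nabla\dv z$ in which $\beta n$ is differentiated are $O(N\eps)$. This proves \eqref{z1}.

The proof of \eqref{z2} is a commutator computation as in \cite{DL}. Write $F_0(\varrho)=H(t,x,y,\rho(y))$. Then $|H|+|\rho\,\partial_\rho H|\le CN$, because $\partial_\rho H=0$ for $\rho\notin[\rho_-,\rho_+]$. Using the mass equation and integrating by parts in $y$, we obtain
\begin{align*}
D_u\Phi(x)=\int&(\nabla J)_\eps\cdot\frac{u(x)-u(y)}\eps F_0(\varrho)+J_\eps\frac{D_u\zeta(x)-D_u\zeta(y)}\eps F_1(\varrho)\\
&+J_\eps\,\big(H-\rho(y)\partial_\rho H\big)\dv u(y)\;dy .
\end{align*}
Both $u$ and $D_u\zeta=\partial_t\zeta+u\cdot n$ have $H^1$ norm at most $C(1+\|u\|_{H^1})$ on $\{|\zeta|<2\ell\}$. Their difference quotients obey the same bound in $L^2$, and \eqref{z2} follows. Finally, for fixed $\eps$ and $N$, $\|\partial_tz\|_\infty$ is bounded by a multiple of $1+\|\partial_t\rho\|_1$. So $z$ is admissible. $\Box$

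\subsection{Action of the capillary force on the test function}

\begin{lemma}\label{lemK}
For almost every $t$, $\;|\mathcal K(z)-\Xi|\le CNY$.
\end{lemma}

\textit{Proof.} In the definition of $\mathcal K(z)$ we substitute
\[
\eps\nabla\rho=\tilde r+sn,\qquad p=p_o+\rho\kappa ss'+\tfrac12(\rho\kappa'-\kappa)s^2 ,
\]
and we integrate one term by parts:
\[
\int\eps\rho\kappa s\,n\cdot\nabla\dv z=-\int\big((\rho\kappa s)'(\tilde r\cdot n+s)+\eps\rho\kappa s\dv n\big)\dv z .
\]
The coefficient of $\dv z$ simplifies, because
\[
p+\tfrac12(\rho\kappa)'|\tilde r+sn|^2-(\rho\kappa s)'(\tilde r\cdot n+s)=p_o-\kappa s^2-\rho\kappa s'\,\tilde r\cdot n+\tfrac12(\rho\kappa)'|\tilde r|^2 .
\]
Therefore $\eps\mathcal K(z)=L_1+L_2+L_3$, where
\begin{align*}
L_1&=\int\kappa\Big(2s\,\tilde r\cdot(\mathbb Dz)n-\rho s'(\tilde r\cdot n)\dv z+\eps\rho\,\tilde r\cdot\nabla\dv z\Big),\\
L_2&=\int\kappa s^2\big(n\cdot(\nabla z)n-\dv z\big)-\eps\rho\kappa s\,\dv n\,\dv z,\\
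L_3&=\int\kappa\,\tilde r\cdot(\nabla z)\tilde r+\Big(\tfrac12(\rho\kappa)'|\tilde r|^2+p_o\Big)\dv z .
\end{align*}

In $n\cdot(\nabla z)n-\dv z$ the terms containing $\nabla\Phi$ cancel, so this quantity is $O(N\eps)$. Hence $|L_2|\le CN\eps\int s\le CN\eps^{3/2}\le CN\eps Y$.

Where $p_o\ne0$ we have $F_1(\rho)=0$. So \eqref{wells} and \eqref{z1} give $|p_o\dv z|\le CN(W_o+\omega^2)$. With \eqref{rt} we get $|L_3|\le CN\eps Y$.

In $L_1$ we insert \eqref{z1}. Since $(1+\rho)\omega\le C(\omega+\sqrt{W_o})$, the remainders contribute at most $CN\int|\tilde r|(\omega+\sqrt{W_o})\le CN\eps Y$, the integral being over $\{|\zeta|<\ell\}$. By \eqref{ode}, with $g(\rho)=\delta/(s+\delta)$,
\[
L_1=\int\beta\kappa s\,\tilde r\cdot n-\int\beta\kappa s\,g\,\tilde r\cdot n+O(N\eps Y).
\]
The second integral is bounded by $C\eps\sqrt E\|g\|_*$. Let $\Psi(\rho)=\int_{\rho_-}^\rho g^2\kappa s$. Since $g^2s\le\delta$, we have $|\Psi|\le C\delta$. Using $g\le1$ and \eqref{coer}, we get
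\[
\|g\|_*^2\le C\Big(\int e+\int\xi\cdot\nabla\Psi(\rho)\Big)\le C(E+\delta).
\]
The lemma now follows from \eqref{rt}. $\Box$

\medskip
\textit{Proof of Proposition \ref{disc}.} Take $\varphi=z$ in \eqref{weak}. By Lemma \ref{lemz}, \eqref{F} and \eqref{basic},
\[
\|z\|_\infty\le CN\eps,\qquad\|\nabla z\|_\infty\le CN,\qquad\|\nabla z\|_2\le CN\sqrt\eps .
\]
Also $\|\mathbb S\|_2\le C\|u\|_{H^1}$ and $\|\rho u\|_2\le\|\rho\|_3\|u\|_6\le C\eps^{-1/2}\|u\|_{H^1}$. Together with \eqref{z2} and \eqref{basic}, this gives
\[
\Big|\int_{t_1}^{t_2}\mathcal K(z)\,dt\Big|\le CN\sqrt\eps+CN\int_{t_1}^{t_2}\Df\,dt .
\]
We conclude with Lemma \ref{lemK}. $\Box$

\section{The relative energy estimate}\label{sRel}

\begin{proposition}\label{main}
For every $N$ satisfying \eqref{N} and all $t_1<t_2$ in $\mathcal I$,
\[
E(t_2)+\int_{t_1}^{t_2}\|v\|_{H^1}^2\,dt\le C\big(E(t_1)+\eps^{1/4}\big)+CN\int_{t_1}^{t_2}Y\,dt .
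\]
\end{proposition}

We prove this for the functional in which $U$ is replaced by $V$:
\[
\tilde E=\int\Big(\frac12\rho|v|^2+e\Big)+\Ev+\Df=\mathcal E+\Df-\int\rho u\cdot V+\frac12\int\rho|V|^2-\int\xi\cdot\nabla\psi-\int f\theta .
\]
By \eqref{rhog} and \eqref{w1}, $\int\rho|w|^2\le C(\Ev+\eps)$. Hence
\begin{equation}\label{equiv}
\tilde E\le C(E+\eps),\qquad E\le C(\tilde E+\eps).
\end{equation}

\subsection{Evolution of the relative energy}

The field $V$ is admissible. We use the definition of $\Df$, inequality \eqref{weak} with $\varphi=V$, and the mass equation tested with $|V|^2/2$. This gives
\begin{equation}\label{ev0}
\big[\tilde E\big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Big(-\int\mathbb S:\nabla v-\int\rho v\cdot D_uV-\mathcal K(V)-\frac d{dt}\int(\xi\cdot\nabla\psi+f\theta)+CN\Df\Big)dt .
\end{equation}
Since $\dv V=0$ and $\eps\nabla\rho=r+s\xi$,
\[
\mathcal K(V)=\int(\xi\cdot\nabla V)\cdot\nabla\psi+\frac1\eps\int\kappa\big(r\cdot(\nabla V)r+s\,r\cdot(\nabla V)^T\xi\big).
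\]
The field $V\dv\xi+\xi\cdot\nabla V-V\cdot\nabla\xi$ is divergence free, hence orthogonal to $\nabla\psi$. With \eqref{ren} and $u=V+v$ we get
\[
-\frac d{dt}\int\xi\cdot\nabla\psi=\int(\xi\cdot\nabla V-D_V\xi)\cdot\nabla\psi+\int\psi\dv(v\dv\xi)-\int\rho\psi'\dv\xi\,\dv u .
\]
Here $\psi=\sigma\chi+\sigma f$. Multiplying the first equation of \eqref{TP} by $v$ and using the stress condition, we find
\[
\sigma\int\chi\dv(v\dv\xi)=-\sigma\int_\Gamma(\dv n)\,v\cdot n=\int\bar\rho D_UU\cdot v+\int\Sigma:\nabla v .
\]
Finally, $\theta=0$ on $\Gamma$, so $\int\chi\dv(\theta(u-U))=0$. With \eqref{ren} this gives
\[
-\frac d{dt}\int f\theta=-\int fD_U\theta-\int f\dv\big(\theta(v+w)\big)+\frac1\sigma\int\theta\rho\psi'\dv u .
\]
We insert these four identities in \eqref{ev0} and use $\nabla\psi=\eps^{-1}\kappa s(r+s\xi)$. The result is
\begin{equation}\label{ev}
\big[\tilde E\big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}(I_1+I_2+I_3+I_4+CN\Df)\,dt,
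\end{equation}
where
\begin{align*}
I_1&=-\frac1\eps\int\kappa\Big(r\cdot(\nabla V)r+s\,r\cdot\big(D_V\xi+(\nabla V)^T\xi\big)+\frac{s^2}2D_V|\xi|^2\Big),\\
I_2&=\int\big(\Sigma+\sigma f(\dv\xi)I-\mathbb S(\rho,\nabla u)\big):\nabla v,\\
I_3&=\int v\cdot(\bar\rho D_UU-\rho D_uV),\\
I_4&=\int f\Big(\sigma v\cdot\nabla\dv\xi-D_U\theta-\theta\dv v-(v+w)\cdot\nabla\theta\Big)+\int\Big(\frac\theta\sigma-\dv\xi\Big)\rho\psi'\dv v .
\end{align*}

\subsection{Estimates of the four terms}

We use repeatedly that $\|f\theta\|_2^2\le CE$ and $\sqrt\eps\le Y\le C$.

\paragraph{The capillary term.} The part of $I_1$ that is quadratic in $r$ is $O(NE)$. In the rest we write $V=U+w$. By Lemma \ref{geo} and \eqref{coer}, the terms without $w$ equal $-\Xi+O(E)$. The terms with $w$ are bounded by
\[
\frac C\eps\int s\,(|r|+s|\theta|)\big(|w|+|(\nabla w)^T\xi|\big)\le C\sqrt E\,\big(\|w\|_*+\|(\nabla w)^T\xi\|_*\big).
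\]
By \eqref{w3},
\begin{equation}\label{I1}
I_1\le-\Xi+CNY .
\end{equation}

\paragraph{The viscous term.} Write $\approx$ for equality up to a term of $L^2$ norm at most $C\sqrt Y$. We have $\nabla U=\nabla U^-+\chi[\nabla U]$. So \eqref{w2} and Lemma \ref{geo} give
\[
\nabla V\approx\nabla U^-+\chi_\eps[\nabla U].
\]
Let $P_\eps=P^-+\chi_\eps[P]$. As functions of $\rho$, the two matrices $2\mu(\rho)(\mathbb DU^-+\chi_\eps[\mathbb DU])$ and $\Sigma^-+\chi_\eps[\Sigma]+P_\eps I$ agree at $\rho_-$ and at $\rho_+$. By \eqref{wells} and \eqref{basic},
\[
\mathbb S(\rho,\nabla V)=2\mu(\rho)\mathbb DV\approx\Sigma^-+\chi_\eps[\Sigma]+P_\eps I .
\]
On the other hand, $\Sigma+\sigma f(\dv\xi)I=\Sigma^-+\chi_\eps[\Sigma]-fQ$. Therefore
\[
I_2\le-\int\mathbb S(\rho,\nabla v):\nabla v-\int fQ:\nabla v-\int P_\eps\dv v+C\sqrt Y\|v\|_{H^1}.
\]

Since $Q\xi=O(\theta)$ and $1-|\xi|^2=O(\theta^2)$, only tangential derivatives of $v$ matter in the second term:
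\[
Q:\nabla v=\sum_{i,k,l}Q_{il}\,\xi_k\,X_{kl}v_i+O(|\theta||\nabla v|).
\]
We move $X_{kl}$ onto $f$ by integration by parts. The $H^{-1}$ bound of Proposition \ref{besov} then gives $|\int fQ:\nabla v|\le C\sqrt E\|v\|_{H^1}$.

For the pressure, choose $b_\pm\in C_c^\infty(0,\infty)$ vanishing near $\rho_\mp$, with $b_\pm(\rho_\pm)=0$ and $\rho_\pm b_\pm'(\rho_\pm)=1$. Comparing again the values at the wells, we find
\[
P_\eps\approx\Pi:=\sum_\pm P^\pm\big(\rho b_\pm'(\rho)-b_\pm(\rho)\big).
\]
By \eqref{ren}, \eqref{basic} and $\|b_\pm(\rho)\|_2\le C\sqrt\eps$,
\[
\int_{t_1}^{t_2}\!\!\int\Pi\dv u=\sum_\pm\Big(\int_{t_1}^{t_2}\!\!\int b_\pm(\rho)D_uP^\pm-\Big[\int b_\pm(\rho)P^\pm\Big]_{t_1}^{t_2}\Big)=O(\sqrt\eps).
\]
Finally we use \eqref{korn}, the bound $\int\rho|v|^2\le CY$ and Young's inequality. For some $c>0$,
\begin{equation}\label{I2}
\int_{t_1}^{t_2}I_2\,dt\le\int_{t_1}^{t_2}\big(-c\|v\|_{H^1}^2+CY\big)dt+C\sqrt\eps .
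\end{equation}

\paragraph{The inertial term.} We decompose
\[
I_3=\int(\bar\rho-\rho)v\cdot D_UU-\int\rho v\cdot\big((v+w)\cdot\nabla V+(U-B)\cdot\nabla w\big)-\int\rho v\cdot D_Bw .
\]
We have $\rho-\bar\rho=(\rho_+-\rho_-)f+O(\sqrt W)$. By \eqref{tr1}, the first integral is at most $C\sqrt Y\|v\|_{H^1}$.

By \eqref{w2}, $\|\theta\nabla w\|_2^2\le CY$. Then \eqref{rhog} gives $\int\rho\theta^2|\nabla w|^2\le CY+CN^2\eps\le CY$. Since $|U-B|\le C|\theta|$ and $|\nabla V|\le CN$, the second integral is $O(NY)$.

In the third we use $\rho\le C\sqrt\rho+C\sqrt W$ and \eqref{w4}:
\[
\Big|\int\rho v\cdot D_Bw\Big|\le C\|\sqrt\rho v\|_2\|D_Bw\|_2+C\sqrt\eps\,\|v\|_6\|D_Bw\|_3 .
\]
As $\|v\|_6\le C(1+\|u\|_{H^1})$, we conclude that
\begin{equation}\label{I3}
I_3\le CNY+C\sqrt Y\|v\|_{H^1}+C\eps^{1/4}(1+\|u\|_{H^1}^2).
\end{equation}

\paragraph{The remaining term.} We use \eqref{tr1}, Lemma \ref{geo}, \eqref{w3} and $\|\rho\psi'\|_2\le C\sqrt\eps$. They give
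\begin{equation}\label{I4}
I_4\le CNY+C\sqrt Y\|v\|_{H^1}.
\end{equation}

\textit{Proof of Proposition \ref{main}.} Insert \eqref{I1}--\eqref{I4} in \eqref{ev}. The integral of $\Xi$ is bounded by Proposition \ref{disc}, and that of $\|u\|_{H^1}^2$ by \eqref{basic}. The terms $\sqrt Y\|v\|_{H^1}$ are absorbed by Young's inequality. We return to $E$ by \eqref{equiv}. $\Box$

\subsection{End of the proof of the main results}

\textit{Proof of Theorem \ref{T2}.} Let $y(t)=E(t)+\eps^{1/4}$, which is bounded by \eqref{basic}, and fix $t_1\in\mathcal I$. Choose the largest $N\ge1$ such that $\delta=2^{-N}\ge\min(y(t_1),\frac12)$. Then \eqref{N} holds, and $\delta\le2y(t_1)\le C\delta$. Proposition \ref{main} and Gronwall's lemma give
\[
Y(t)\le C\delta\,e^{C_1N(t-t_1)}\qquad\text{for }t\in\mathcal I,\ t\ge t_1,
\]
with $C_1$ independent of $t_1$, $N$ and $\eps$. Let $\tau_0=(\ln2)/(2C_1)$, so that $e^{C_1N\tau_0}=\delta^{-1/2}$. Using Proposition \ref{main} once more, we obtain
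\[
y(t)+\int_{t_1}^t\|v\|_{H^1}^2\le Cy(t_1)^{1/2}\qquad\text{for }t\in\mathcal I\cap[t_1,t_1+\tau_0].
\]
Since $u-U=v+w$, estimate \eqref{w1} then gives $\int_{t_1}^t\|u-U\|_{H^1}^2\le Cy(t_1)^{1/4}$.

The length $\tau_0$ does not depend on $\eps$. Starting from $t_1=0$, we cover $[0,T]$ in at most $2T/\tau_0+1$ such steps, with a new choice of $N$ at each step. This proves the theorem, with some $\gamma\in(0,1)$. $\Box$

\medskip
\textit{Proof of Theorem \ref{T3}.} Take $\rho_0^\eps=q\big(\theta(0,\cdot)/\eps,\frac12(\rho_-+\rho_+)\big)$, and a smooth $u_0^\eps$ with $\|u_0^\eps-U(0)\|_2\le\eps$. At $t=0$ we then have $r=s(\nabla\theta-\xi)$, $W_o=0$ and $s+|f|\le Ce^{-c|\theta|/\eps}$. Moreover $|\nabla\theta-\xi|^2+1-|\xi|^2\le C\theta^2$. Hence
\[
E(0)\le C\eps^2+C\int\Big(\frac{\theta^2}\eps+|\theta|\Big)e^{-c|\theta|/\eps}\le C\eps^2 .
\]

The convergence of the velocities is contained in Theorem \ref{T2}. For the densities, \eqref{tr1} gives $\|\rho-\bar\rho\|_2^2\le C(\|f\|_1+\eps)\le C(\sqrt E+\eps)$. Finally, $\nabla\chi=n\,\mathcal H^{d-1}|_\Gamma$, so
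\begin{align*}
\frac\eps2\kappa|\nabla\rho|^2+\frac W\eps-\sigma\mathcal H^{d-1}|_\Gamma&=e+\sigma\,\xi\cdot\nabla f,\\
\eps\kappa\nabla\rho\otimes\nabla\rho-\sigma\,n\otimes n\,\mathcal H^{d-1}|_\Gamma&=\kappa\,r\otimes\nabla\rho+\sigma\,\xi\otimes\nabla f .
\end{align*}
By \eqref{basic}, \eqref{coer} and \eqref{tr1}, both right-hand sides are $O(\sqrt E)$ in the dual of $C^1(\T)$. $\Box$

\end{document}
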